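\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
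\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Boundary singularities of anisotropic harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anisotropic harmonic maps, boundary regularity, singular set, inner variations, calibrations, Schottky groups}
\subjclass[2020]{49N60, 58E20, 35J57, 30F40}

\begin{abstract}
We study minimizers of quadratic elliptic energies among maps from a $d$-dimensional domain into a compact simply connected manifold. For the Dirichlet energy, a theorem of Schoen and Uhlenbeck excludes singularities at the boundary. We show that for anisotropic energies this fails in every dimension $d\geq4$, even for an explicit polynomial integrand on the unit ball with the identity as boundary datum. We then determine how large the boundary singular set can be. If the integrand is analytic, or if it splits at the boundary values, this set has Hausdorff dimension strictly less than $d-3$, which gains a full dimension on the classical estimate. Within this class, every value in $[0,d-3)$ occurs. The upper bound rests on a Rellich-type inequality, and the examples are calibrated maps whose singular sets are built from limit sets of Schottky groups.
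\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and state of the art}

Let $D\subseteq\R^d$ be a bounded open set of class $C^1$, and let $\cN\subseteq\R^L$ be a smooth, compact, connected and simply connected manifold without boundary. By an \emph{elliptic integrand} we mean a smooth function $W(x,z,\zeta)$ of
\[
x\in\overline D,\qquad z\in\cN,\qquad \zeta=(\zeta_1,\dots,\zeta_d)\in(T_z\cN)^d,
\]
which is a positive definite quadratic form in $\zeta$. Given a Lipschitz map $g\colon\partial D\to\cN$, we consider the problem
\begin{equation}\label{eq:problem}
\min\left\{\int_DW(x,u,\nabla u)\dd x\colon u\in H^1(D;\cN),\ u=g\text{ on }\partial D\right\}.
\end{equation}
The choice $W=|\zeta|^2$ gives minimizing harmonic maps. The model anisotropic example is the Oseen--Frank energy of nematic liquid crystals, after the addition of a null Lagrangian \cite{HKL86}. For a minimizer $u$, we denote by $\Sing(u)$ the closed set of points of $\overline D$ near which $u$ has no continuous representative, and we call the other points \emph{regular}. This paper is about the set $\Sing(u)\cap\partial D$. We first review what is known about it, and we state our results in Section~\ref{sec:main}.

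\subsection*{Energies with a monotonicity formula}
A quadratic form on $(T_z\cN)^d$ is said to \emph{split} if it can be written as
\[
\sum_{\alpha,\beta=1}^d\gamma^{\alpha\beta}\,h(\zeta_\alpha,\zeta_\beta),
\]
with $\gamma$ a positive definite matrix and $h$ a scalar product on $T_z\cN$. When $W$ splits everywhere and $\gamma$ does not depend on $z$, the rescaled energy is almost monotone and blow-ups are homogeneous. Interior singularities do occur, as the minimizer $x/|x|$ shows \cite{Lin87}, but they stay away from the boundary.

\begin{theorem}[Complete boundary regularity, \cite{SU83}]\label{thm:SU}
If $W=|\zeta|^2$ and $\partial D$ and $g$ are smooth, then every minimizer of \eqref{eq:problem} is smooth in a neighborhood of $\partial D$.
\end{theorem}

Jost and Meier \cite{JM83} proved the corresponding statement for bounded $\R^L$-valued minimizers of split functionals. Extensions to $p$-growth are due to Hardt and Lin \cite{HL87} and to Duzaar, Grotowski and Kronz \cite{DGK04}. All these proofs depend on the special structure of the integrand.

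\subsection*{General quadratic energies}
For a general $W$ no monotonicity formula is available. The methods of Giaquinta and Giusti \cite{GG82}, of Hardt, Kinderlehrer and Lin \cite{HKL86,HKL88} and of Luckhaus \cite{Luc88} give the following; see also \cite{CL22}.

\begin{theorem}[Partial regularity]\label{thm:partial}
Every minimizer of \eqref{eq:problem} satisfies $\cH^{d-2}(\Sing(u))=0$.
\end{theorem}

Higher integrability of the gradient lowers the dimension to $d-2-\varepsilon$, for some small $\varepsilon>0$. This estimate treats interior and boundary points alike, and it leaves two questions. Does Theorem~\ref{thm:SU} hold for all elliptic integrands? If not, how large can $\Sing(u)\cap\partial D$ be? Giaquinta \cite{Gia78} constructed a weak solution of a quasilinear elliptic system with a boundary singularity. To our knowledge, however, no minimizer of \eqref{eq:problem} with smooth data was known to have one, and no bound better than $d-2-\varepsilon$ was available for $d\geq4$.

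\section{Main results}\label{sec:main}

From now on $d\geq4$, and $e$ denotes the last vector of the canonical basis of $\R^d$. Our first result answers the first question in the negative. For $u\colon D\to\Sp^{d-1}$ and $\kappa>0$, consider the integrand
\begin{equation}\label{eq:explicit}
\begin{aligned}
W_\kappa(u,\nabla u):={}&|\nabla u|^2-2|(u\cdot\nabla)u|^2+(d-2)|\partial_du|^2\\
&+\kappa\left(|(u\cdot\nabla)u+\partial_du|^2+|\nabla u|^2-|(u\cdot\nabla)u|^2-\frac{(\dive u)^2}{d-1}\right).
\end{aligned}
\end{equation}

\begin{theorem}[A boundary singularity]\label{thm:point}
Let $d\geq4$ and let $\kappa$ be large enough, depending on $d$. Then $W_\kappa$ is an elliptic integrand, and the unique minimizer of \eqref{eq:problem} with $D=B_1$, $\cN=\Sp^{d-1}$ and $g(x)=x$ is
\[
u(x)=2(1+x_d)\frac{x+e}{|x+e|^2}-e.
\]
In particular, $\Sing(u)=\{-e\}\subseteq\partial B_1$.
\end{theorem}

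This map sends $x$ to the point where the ray from the south pole through $x$ leaves the ball. The anisotropy thus moves the singularity of $x/|x|$ from the center all the way to the boundary.

We turn to the second question. Our upper bound uses a unique continuation property, which is guaranteed by either of the following conditions.

\begin{assumption}\label{ass}
Let $x_0\in\partial D$. At least one of the following holds.
\begin{enumerate}[label=(\Roman*)]
\item The manifold $\cN$ and the function $W(x_0,\cdot,\cdot)$ are real analytic.
\item The quadratic form $W(x_0,g(x_0),\cdot)$ splits.
\end{enumerate}
\end{assumption}

Condition (I) puts no restriction on the anisotropy, and it covers \eqref{eq:explicit}. Condition (II) concerns a single point of the target.

\begin{theorem}[Dimension bound]\label{thm:bound}
Let $d\geq4$ and let $T\subseteq\partial D$ be a compact set at every point of which Assumption~\ref{ass} holds. Then there exists $\varepsilon>0$, depending on $D$, $T$, $\cN$, $W$ and $g$, such that every minimizer $u$ of \eqref{eq:problem} satisfies
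\[
\dim_{\cH}\big(\Sing(u)\cap T\big)\leq d-3-\varepsilon.
\]
\end{theorem}

Adding dummy variables to Theorem~\ref{thm:point} gives boundary singular sets of dimension $d-4$, and one might expect this to be the true bound. It is not. Since Theorem~\ref{thm:bound} is proved by a local argument, we state the examples in the half-space $\R^d_+:=\{x_d>0\}$.

\begin{definition}\label{def:half}
Let $W=W(z,\zeta)$ be an elliptic integrand independent of $x$, and let $z_0\in\cN$. A map $u\colon\R^d_+\to\cN$ is a \emph{half-space minimizer with boundary value $z_0$} if $u=z_0$ on $\partial\R^d_+$ and, for every $R>0$, it belongs to $H^1(B_R\cap\R^d_+;\cN)$ and minimizes the energy there among maps with the same trace.
\end{definition}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $d\geq4$ and $0\leq\delta<d-3$. There exist a sphere $\cN$, an elliptic integrand $W=W(z,\zeta)$ and a half-space minimizer $u$ such that Assumption~\ref{ass} holds at every point of $\partial\R^d_+$, the map $u$ is smooth in $\R^d_+$, and
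\[
\dim_{\cH}\big(\Sing(u)\cap\partial\R^d_+\big)=\delta.
\]
\end{theorem}

\subsection*{Further remarks}
The same construction gives bounded $\R^L$-valued minimizers of functionals $\int A(u)\nabla u\cdot\nabla u$ with boundary singularities, see Remark~\ref{rmk:euclid}. So the splitting hypothesis cannot be removed from the theorem of Jost and Meier either.

Our examples are analytic when $\delta$ is an integer. For the other values of $\delta$ they are of class $C^\infty$ and satisfy (II). We do not know whether an analytic integrand can produce a dimension larger than $d-4$, nor whether Theorem~\ref{thm:bound} remains true without Assumption~\ref{ass}.

\section{Sketch of the proofs}

Write $x=(y,t)\in\R^{d-1}\times\R$. Let $v$ be a half-space minimizer, extended by its boundary value to $\{t<0\}$. Sliding $v$ into the half-space preserves the boundary condition, while sliding it out does not. The first inner variation therefore has a sign, and no regularity of $v$ is needed to see this. One-sided variations of this kind were used by Savar\'e \cite{Sav98} for Besov estimates in Lipschitz domains, and by Ognibene and Velichkov \cite[Section~4.4]{OV} to obtain a Pohozaev inequality for optimal partitions. Here they give the Rellich-type estimate
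\[
\int_{B_r'\setminus\Sing(v)}|\partial_tv|^2\dd y\leq Cr^{d-3}.
\]
By unique continuation and compactness, the reverse inequality holds in balls centered at singular points. An integrable function can concentrate at this rate only on an $\cH^{d-3}$-null set. This way of estimating a singular set without monotonicity goes back to Schoen, Simon and Almgren \cite{SSA77}; see \cite{DPM17} for a version at free boundaries.

The examples solve a first order system
\begin{equation}\label{eq:system}
t\,\partial_\alpha u=\xi_\alpha(u),\qquad\alpha=1,\dots,d,
\end{equation}
where the $\xi_\alpha$ are vector fields on $\cN$. We choose $W$ so that $W(u,\nabla u)$ and $W(u,\nabla u-\xi(u)/t)$ differ by a divergence, which makes the solutions of \eqref{eq:system} minimizing. This is a geodesic field in the sense of Weyl \cite{Wey35}. The device of letting the values of a singular solution determine the coefficients is due to Giusti and Miranda \cite{GM68}.

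The main difficulty is to keep $W$ smooth at the boundary value, a single point onto which all of $\partial\R^d_+$ is collapsed. Near a regular boundary point our maps have the form $u=t\,U(y)$, and for smooth $\xi_\alpha$ the system \eqref{eq:system} forces $\partial_jU$ to be a quadratic polynomial in $U$. We thus need a solution of a quadratic system which blows up on a Cantor set, like the inverse of the distance. In one complex variable, quadratic systems solved by automorphic functions go back to Halphen, see \cite{Gui07}. We build one in higher dimension from a Schottky group, using the Riemann--Hilbert correspondence and polynomial approximation.

\subsection{Plan of the paper}
Section~\ref{sec:prelim} collects the basic estimates for minimizers. Theorem~\ref{thm:bound} is proved in Section~\ref{sec:bound}. Section~\ref{sec:calib} contains the calibration and the proof of Theorem~\ref{thm:point}, and Section~\ref{sec:cantor} the proof of Theorem~\ref{thm:sharp}. The last two sections do not depend on Sections~\ref{sec:prelim} and~\ref{sec:bound}.

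\subsection{Notation}
\begin{itemize}
\item $B_r^+(x):=B_r(x)\cap\R^d_+$ and $B_r'(x):=B_r(x)\cap\partial\R^d_+$; the center is omitted when $x=0$.
\item $\theta(u,x,r):=r^{2-d}\int_{B_r^+(x)}|\nabla u|^2$.
\item $W(z;\zeta,\zeta')$ is the symmetric bilinear form associated with $W(z,\cdot)$.
\item For $\Phi\colon\cN\to\R^d$ and $\zeta\in(T_z\cN)^d$, we set $\mathrm d\Phi[\zeta]:=\sum_\alpha \mathrm d\Phi^\alpha(z)\,\zeta_\alpha$. Thus $\dive(\Phi(u))=\mathrm d\Phi[\nabla u]$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

The results of this section are essentially those of \cite{HKL86,HKL88,Luc88}. We include the arguments because we need them at the boundary and for varying integrands. Simple connectedness of $\cN$ enters only through the next lemma. Its proof composes $w$ with a singular retraction onto $\cN$, which is why the constant does not depend on the domain.

\begin{lemma}[Extension, {\cite[Section 6]{HL87}}]\label{lemma:ext}
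Let $O\subseteq\R^d$ be a bounded Lipschitz domain. Let $w\in H^1(O;\R^L)$ take values in the convex hull of $\cN$ and have trace in $\cN$. Then there is $\tilde w\in H^1(O;\cN)$ with the same trace and $\int_O|\nabla\tilde w|^2\leq C(\cN)\int_O|\nabla w|^2$.
\end{lemma}

After a $C^1$ change of variables, a minimizer of \eqref{eq:problem} becomes a minimizer in a half-ball, with a Lipschitz datum $g$ on the flat part. We extend $g$ constantly in $t$. We also extend $W$ to all $\zeta\in(\R^L)^d$ by adding the squared norm of the normal part. The coefficients of $W$ are then uniformly continuous in $(x,z)$, and $C_W^{-1}|\zeta|^2\leq W\leq C_W|\zeta|^2$. We write $\Pi$ for the nearest point projection onto $\cN$.

\begin{proposition}\label{prop:basic}
Let $u$ be a minimizer in $B_r^+(x)$, with $x\in\partial\R^d_+$ and $u=g$ on $B_r'(x)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is $C=C(d,\cN,C_W)$ such that
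\[
\theta(u,x,r/2)\leq Cr^{-d}\int_{B_r^+(x)}|u-g|^2+Cr^2\Lip(g)^2.
\]
\item There are $\varepsilon_0,r_0>0$, depending also on $\Lip(g)$ and on the modulus of continuity of the coefficients, with the following property. If $r\leq r_0$ and $\theta(u,x,r)<\varepsilon_0$, then $u$ is H\"older continuous in the closure of $B^+_{r/4}(x)$, with uniform estimates.
\end{enumerate}
The same holds in interior balls, with the mean of $u$ in place of $g$.
\end{proposition}

\begin{proof}
For $r/2\leq\rho<\rho'\leq r$, let $\eta$ be a cutoff function between $B_\rho(x)$ and $B_{\rho'}(x)$. Minimality and Lemma~\ref{lemma:ext}, applied to $u+\eta(g-u)$, give
\[
\int_{B_\rho^+(x)}|\nabla u|^2\leq C\int_{B_{\rho'}^+(x)\setminus B_\rho^+(x)}|\nabla u|^2+C\int_{B_r^+(x)}\left(\frac{|u-g|^2}{(\rho'-\rho)^2}+|\nabla g|^2\right).
\]
Hole filling and the usual iteration yield (i).

For (ii), we claim that for some $\tau\in(0,1/4)$ we have
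\begin{equation}\label{eq:decay}
\theta(u,x,\tau r)\leq\tfrac14\big(\theta(u,x,r)+r\big)\qquad\text{whenever $\theta(u,x,r)+r$ is small enough.}
\end{equation}
Consider a sequence of minimizers with $\varepsilon_k^2:=\theta(u_k,x_k,r_k)+r_k\to0$, and rescale them to $B_1^+$. The rescaled data satisfy $\Lip(g_k)=o(\varepsilon_k)$. Along a subsequence, $u_k$ converges in $L^2$ to a constant $z$, and the integrands converge uniformly to some $W_\infty$ independent of $x$. Moreover $w_k:=(u_k-g_k)/\varepsilon_k$ converges, weakly in $H^1$ and strongly in $L^2$, to a map $w\colon B_1^+\to T_z\cN$ which vanishes on $B_1'$ and satisfies $\int|\nabla w|^2\leq1$.

Let $\psi\in C_c^\infty(B_1^+;T_z\cN)$. The competitor $\Pi(u_k+\varepsilon_k\psi)$ is uniformly close to $u_k$, and its gradient is $\nabla u_k+\varepsilon_k\nabla\psi+o(\varepsilon_k)$ in $L^2$. Comparing energies, we get
\[
2\int W_\infty(z;\nabla w,\nabla\psi)+\int W_\infty(z,\nabla\psi)\geq0.
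\]
Hence $w$ solves an elliptic system with constant coefficients, and $\int_{B_{2\tau}^+}|w|^2\leq C\tau^{d+2}$. By (i), $\limsup_k\varepsilon_k^{-2}\theta(u_k,0,\tau)\leq C\tau^2$. This proves \eqref{eq:decay} if $C\tau^2<1/4$. The interior case is identical, and (ii) follows by iteration and Morrey's lemma.
\end{proof}

We record three consequences. A boundary point $x$ is singular exactly when $\theta(u,x,r)\geq\varepsilon_0$ for all small $r$, while $\theta(u,x,r)\to0$ at regular points. Next, $\cH^{d-2}(\Sing(u))=0$. Finally, for half-space minimizers scaling removes the restriction $r\leq r_0$. For these, the standard theory in a chart of $\cN$ improves (ii) to smoothness up to the flat boundary, with uniform bounds on all derivatives in a smaller half-ball; see \cite{GG82,Gia83,JM83}.

\begin{proposition}[Compactness]\label{prop:compact}
Let $u_k$ be minimizers in $B_{R_k}^+$, with $R_k\to\infty$, for integrands $W_k$ with a common constant $C_W$ and for data $g_k$. Assume that $g_k(0)\to z_0$, that $\Lip(g_k)\to0$, and that the coefficients of $W_k$ converge locally uniformly to those of an elliptic integrand $W(z,\zeta)$. Then a subsequence converges, strongly in $H^1(B_R^+)$ for every $R$, to a half-space minimizer for $W$ with boundary value $z_0$.
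\end{proposition}

\begin{proof}
By Proposition~\ref{prop:basic}(i), we may assume that $u_k\to u$ weakly in $H^1$ and strongly in $L^2$ on every half-ball. We may also assume that the measures $(|\nabla u_k|^2+|\nabla u|^2)\dd x$ converge weakly to a Radon measure $\nu$. Fix $\rho$ with $\nu(\partial B_\rho)=0$. Let $v$ be a competitor for $u$ in $B_\rho^+$, extended by $u$. The maps $v_k:=\Pi(v+g_k-z_0)$ equal $g_k$ on the flat boundary and converge strongly to $v$.

In the shell $O:=B_{\rho+h}^+\setminus\overline{B_\rho}$, interpolate linearly between $v_k$ and $u_k$ and apply Lemma~\ref{lemma:ext}. Since $v_k-u_k\to0$ in $L^2(O)$, the resulting map has energy at most $C\nu(\overline O)+o(1)$ in $O$. Using it as a competitor and then letting $h\to0$, we find
\[
\limsup_{k\to\infty}\int_{B_\rho^+}W_k(x,u_k,\nabla u_k)\leq\int_{B_\rho^+}W(v,\nabla v).
\]
Take $v=u$ and expand the square to obtain $\int_{B_\rho^+}W_k(x,u_k,\nabla u_k-\nabla u)\to0$. So the convergence is strong, and the same inequality for general $v$ shows that $u$ is a minimizer.
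\end{proof}

\section{The Rellich inequality and the dimension bound}\label{sec:bound}

For a half-space minimizer $v$, we set $S(v):=\Sing(v)\cap\partial\R^d_+$ and
\[
\mu_v(E):=\int_{E\setminus S(v)}|\partial_tv(y,0)|^2\dd y\qquad\text{for Borel sets }E\subseteq\partial\R^d_+.
\]

\begin{lemma}[Rellich inequality]\label{lemma:rellich}
Every half-space minimizer satisfies $\mu_v(B_1')\leq C\int_{B_2^+}|\nabla v|^2$, with $C=C(d,C_W)$. In particular, $\mu_v$ is a Radon measure.
\end{lemma}

\begin{proof}
Extend $v$ by its boundary value $z_0$ to $\{t<0\}$. For $\eta\in C_c^\infty(\R^d)$ and small $\tau$, let $v_\tau(x):=v(x-\tau\eta(x)e)$. A change of variables shows that the derivative of the energy of $v_\tau$ at $\tau=0$ is
\[
\mathcal L(\eta):=\int_{\R^d_+}J\cdot\nabla\eta\dd x,\qquad J^\alpha:=W(v,\nabla v)\,\delta_{\alpha d}-\partial_{\zeta_\alpha}W(v,\nabla v)\cdot\partial_tv.
\]
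If $\eta\geq0$ and $\tau>0$, then $v_\tau=z_0$ on $\{t\leq0\}$, so $v_\tau$ is a competitor. Therefore
\begin{equation}\label{eq:sign}
\mathcal L(\eta)\geq0\qquad\text{for all }\eta\geq0.
\end{equation}
If $\eta$ is supported in $\R^d_+$, both signs of $\tau$ are allowed, so $\dive J=0$ in $\R^d_+$. At a regular boundary point the tangential derivatives of $v$ vanish, and Euler's identity gives $J^d=W-2W=-W$. Integrating by parts, we obtain
\[
\mathcal L(\eta)=\int_{\partial\R^d_+}W(v,\nabla v)\,\eta\dd y\qquad\text{if the support of $\eta$ does not meet }\Sing(v).
\]
Now fix $\eta_0\in C_c^\infty(B_2)$ with $\eta_0\geq0$ and $\eta_0=1$ on $B_1$. For every $\eta\in C_c^\infty(B_1\setminus\Sing(v))$ with $0\leq\eta\leq1$, inequality \eqref{eq:sign} applied to $\eta_0-\eta$ gives
\[
C_W^{-1}\int\eta\dd\mu_v\leq\mathcal L(\eta)\leq\mathcal L(\eta_0)\leq C\int_{B_2^+}|\nabla v|^2.
\]
We conclude by taking the supremum over $\eta$.
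\end{proof}

\begin{lemma}[Unique continuation]\label{lemma:uc}
Let $v$ be a half-space minimizer with boundary value $z_0$, for which Assumption~\ref{ass} holds. If $\mu_v(B_1')=0$, then $v\equiv z_0$.
\end{lemma}

\begin{proof}
In a chart of $\cN$ centered at $z_0$, the Euler--Lagrange system near a regular point reads
\begin{equation}\label{eq:EL}
\sum_{\alpha,\beta,j}a^{\alpha\beta}_{ij}(v)\,\partial_\alpha\partial_\beta v^j=Q_i(v,\nabla v),
\end{equation}
where $a$ is the matrix of $W$ and $Q_i$ is quadratic in $\nabla v$. Choose a small ball $B\subseteq B_1$, centered on $B_1'$, which contains no singular points. On $B\cap\partial\R^d_+$ we have $\nabla v=0$, and then $\nabla^2v=0$ by \eqref{eq:EL}. Hence $v$, extended by $z_0$, is a $C^2$ solution in $O:=B\cup(\R^d_+\setminus\Sing(v))$. This set is connected, because $\cH^{d-2}(\Sing(v))=0$.

Let $Z\neq\emptyset$ be the interior of $\{v=z_0\}$ in $O$, and let $x\in\overline Z\cap O$. In case (I), $v$ is analytic near $x$ by \cite{Mor58}. In case (II), we freeze the coefficients of \eqref{eq:EL} at $v=0$ and use that $\nabla v$ and $\nabla^2v$ are locally bounded. This gives
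\[
\Big|\sum_{\alpha,\beta}\gamma^{\alpha\beta}\partial_\alpha\partial_\beta v\Big|\leq C\big(|v|+|\nabla v|\big)
\]
in a ball around $x$. By Aronszajn's theorem \cite{Aro57}, a solution of this inequality which vanishes on an open subset of the ball vanishes in the whole ball. In both cases $x\in Z$, so $Z=O$.
\end{proof}

It is enough to prove Theorem~\ref{thm:bound} when $T$ lies in a single boundary chart, and we work in that chart. Let $\cM$ be the class of all half-space minimizers for the integrands $W(x_0,\cdot,\cdot)$ with boundary values $g(x_0)$, as $x_0$ ranges over $T$. Assumption~\ref{ass} is preserved by linear changes of variables, so Lemma~\ref{lemma:uc} applies in $\cM$. The class $\cM$ is invariant under dilations and horizontal translations, and it is compact by Proposition~\ref{prop:compact}.

\begin{proposition}\label{prop:null}
Every $v\in\cM$ satisfies $\cH^{d-3}(S(v))=0$.
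\end{proposition}

\begin{proof}
We claim that there is $c>0$ such that
\begin{equation}\label{eq:lower}
\mu_v(B_r'(x))\geq c\,r^{d-3}\qquad\text{for all }v\in\cM,\ x\in S(v),\ r>0.
\end{equation}
Otherwise, after scaling, we find $v_k\in\cM$ with $0\in S(v_k)$ and $\mu_{v_k}(B_1')\to0$. A subsequence converges strongly to some $v\in\cM$, and $\theta(v,0,1)\geq\varepsilon_0$. By Proposition~\ref{prop:basic} and the comments after it, the convergence is in $C^1$ near every regular boundary point of $v$. Thus $\mu_v(B_1')=0$, and $v$ is constant by Lemma~\ref{lemma:uc}. This is a contradiction.

By \eqref{eq:lower} and Vitali's covering lemma, $\cH^{d-3}(S)\leq C\mu_v(O)$ for every compact $S\subseteq S(v)$ and every relatively open $O\supseteq S$. Since $\mu_v$ is a Radon measure and $\mu_v(S)=0$, the right-hand side can be made arbitrarily small.
\end{proof}

The passage to an exponent below $d-3$ is a compactness argument of Almgren's type.

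\begin{proof}[\bf Proof of Theorem~\ref{thm:bound}]
Write $S_u:=\Sing(u)\cap T$. We claim that there are $\delta\in(0,d-3)$ and $\bar r>0$ with the following property. For every minimizer $u$, every $x\in S_u$ and every $r\leq\bar r$, the set $S_u\cap B_r(x)$ is covered by finitely many balls, centered in $S_u$, whose radii satisfy
\begin{equation}\label{eq:cover}
\sum_ir_i^\delta\leq\tfrac12r^\delta.
\end{equation}
Iterating \eqref{eq:cover} gives $\cH^\delta(S_u)=0$, and hence the theorem.

Suppose the claim fails along sequences $\delta_k\uparrow d-3$, $r_k\to0$, $u_k$ and $x_k$. By Proposition~\ref{prop:compact}, a subsequence of $u_k(x_k+r_k\,\cdot)$ converges strongly to some $v\in\cM$. By Proposition~\ref{prop:null}, the compact set $S(v)\cap\overline{B_1}$ is covered by finitely many open balls with radii $\rho_i$ such that $\sum_i(2\rho_i)^{d-3}<1/2$. For large $k$, this inequality also holds with exponent $\delta_k$.

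The lower bound $\theta\geq\varepsilon_0$ passes to the limit, so limits of singular points are singular. Therefore, for large $k$, the same balls cover $r_k^{-1}(S_{u_k}-x_k)\cap B_1$. Discard the balls which miss this set, and recenter the others in it, doubling their radii. This gives \eqref{eq:cover}, a contradiction.
\end{proof}

\section{Calibrations and point singularities}\label{sec:calib}

\begin{proposition}[Calibration]\label{prop:calib}
Let $W(z,\zeta)$ be an elliptic integrand, let $\xi=(\xi_1,\dots,\xi_d)$ be smooth vector fields on $\cN$, and let $\Phi\colon\cN\to\R^d$ be smooth. Assume that $\xi(z_0)=0$, that $\Phi(z_0)=0$, and that for all $z$ and $\zeta$
\begin{equation}\label{eq:calib}
2W(z;\xi(z),\zeta)=\mathrm d\Phi[\zeta],\qquad \mathrm d\Phi[\xi]=2\Phi^d.
\end{equation}
Let $u$ belong to $H^1(B_R^+;\cN)$ for every $R$, equal $z_0$ on $\partial\R^d_+$, and solve \eqref{eq:system}. Then, in every bounded Lipschitz domain $D\subseteq\R^d_+$, the map $u$ is the unique minimizer for its own trace.
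\end{proposition}

\begin{proof}
Let $v$ be a competitor in $D$, extended by $u$ to $\R^d_+$. By \eqref{eq:calib} we have $W(z,\xi)=\Phi^d$, and therefore
\begin{equation}\label{eq:square}
W\Big(v,\nabla v-\frac{\xi(v)}t\Big)=W(v,\nabla v)-\frac{\mathrm d\Phi[\nabla v]}t+\frac{\Phi^d(v)}{t^2}=W(v,\nabla v)-\dive\frac{\Phi(v)}t.
\end{equation}
Since $\mathrm d\Phi(z_0)=0$, we have $|\Phi(z)|\leq C|z-z_0|^2$ and $|\mathrm d\Phi(z)|\leq C|z-z_0|$. By Hardy's inequality, $(v-z_0)/t$ and $(u-z_0)/t$ are square integrable on bounded sets. So the field $F:=(\Phi(v)-\Phi(u))/t$ has bounded support and satisfies $F\in W^{1,1}(\R^d_+)$ and $F/t\in L^1(\R^d_+)$. A cutoff in $t$ then shows that $\int\dive F=0$. Subtracting \eqref{eq:square} for $u$ from \eqref{eq:square} for $v$, we obtain
\[
\int_DW(v,\nabla v)-\int_DW(u,\nabla u)=\int_DW\Big(v,\nabla v-\frac{\xi(v)}t\Big)\geq0.
\]
If equality holds, then $v$ and $u$ solve the same ordinary differential equation on almost every vertical line. They agree for large $t$, so $v=u$.
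\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:point}]
After a translation, the domain is $B_1(e)\subseteq\R^d_+$ and the map is
\[
u(x)=\frac{2tx}{|x|^2}-e.
\]
It takes values in $\Sp^{d-1}$, equals $z_0:=-e$ on $\partial\R^d_+$, and satisfies $|\nabla u|\leq C/|x|$. On $\partial B_1(e)=\{|x|^2=2t\}$ it equals $x-e$, as required.

We regard $\zeta$ as a $d\times d$ matrix with columns $\zeta_\alpha\perp z$. Set
\[
a:=1+z_d,\qquad P:=I-z\otimes z,\qquad b:=Pe=e-z_dz.
\]
Direct differentiation gives $t\nabla u=\xi(u)$, where
\[
\xi(z):=aI-(z+e)\otimes z=aP-b\otimes z.
\]
We have $\xi z=-b$, $\xi e=b$, $\xi P=aP$ and $\tr\xi=(d-1)a$. Define
\[
\Phi(z):=2a\big(z+(d-2)e\big),\qquad\text{so that}\qquad\tfrac12\mathrm d\Phi[\zeta]=a\tr\zeta+e\cdot\zeta z+(d-2)\,e\cdot\zeta e.
\]
Both $\xi$ and $\Phi$ vanish at $-e$. Since $e\cdot b=a(1-z_d)$, we find
\[
\tfrac12\mathrm d\Phi[\xi]=(d-1)a^2+(d-3)a(1-z_d)=2a(d-2+z_d)=\Phi^d.
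\]
This is the second identity in \eqref{eq:calib}. For the first one, write $W_\kappa=W_0+\kappa W'$, where
\[
W_0=|\zeta|^2-2|\zeta z|^2+(d-2)|\zeta e|^2,\qquad W'=|\zeta(z+e)|^2+\Big|\zeta P-\frac{\tr\zeta}{d-1}P\Big|^2.
\]
Both squares in $W'$ vanish at $\zeta=\xi$. Since the columns of $\zeta$ are orthogonal to $z$, we get
\[
W_\kappa(z;\xi,\zeta)=(a\tr\zeta-e\cdot\zeta z)+2\,e\cdot\zeta z+(d-2)\,e\cdot\zeta e=\tfrac12\mathrm d\Phi[\zeta].
\]

It remains to check ellipticity. By compactness of $\{(z,\zeta)\colon|\zeta|=1\}$, it suffices to show that $W_0>0$ whenever $W'=0$ and $\zeta\neq0$. At $z=-e$ we have $W_0=|\zeta|^2+(d-4)|\zeta e|^2>0$, and this is where $d\geq4$ is used. If $z\neq-e$ and $W'=0$, then $\zeta P=\tau P$ for some $\tau\in\R$, and $0=\zeta(z+e)=\tau b+a\,\zeta z$. Hence $\zeta=(\tau/a)\xi$ and $W_0=(\tau/a)^2\Phi^d>0$. The theorem now follows from Proposition~\ref{prop:calib}.
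\end{proof}

\section{Singular sets of fractional dimension}\label{sec:cantor}

Suppose that $(W,\xi,\Phi,u)$ satisfy the hypotheses of Proposition~\ref{prop:calib}. We can add a horizontal variable $x_\alpha$ on which $u$ does not depend, by setting $\xi_\alpha=0$ and $\Phi^\alpha=0$ and adding $|\zeta_\alpha|^2$ to $W$. This multiplies the singular set by a line. So the proof of Theorem~\ref{thm:point} gives Theorem~\ref{thm:sharp} for integer $\delta$, and it remains to treat the case
\[
0<\delta<1,\qquad m:=d-1\geq3.
\]
We shall obtain $W(z_0,\zeta)=|\zeta|^2$ in a chart, so (II) survives the addition of variables.

\subsection{The group}
Let $G$ be the identity component of the Lorentz group of $\R^{m+1,1}$. It acts by M\"obius transformations on $\Sp^m=\R^m\cup\{\infty\}$, where $\eta\in\Sp^m$ is identified with the null ray through $\hat\eta:=(1,\eta)$. Fix a basis $n_0,e_1,\dots,e_m,n_\infty$ in which $y\in\R^m$ corresponds to $n(y):=n_0+y+\frac12|y|^2n_\infty$ and $\infty$ corresponds to $n_\infty$. The similarity $w\mapsto y+tw$ is the element $a(y,t)\in G$ given by
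\begin{equation}\label{eq:a}
a(y,t)n_0=n(y)/t,\qquad a(y,t)e_j=e_j+y_jn_\infty,\qquad a(y,t)n_\infty=t\,n_\infty.
\end{equation}
Let $X_1,\dots,X_d$ be the left-invariant vector fields on $G$ determined by
\begin{equation}\label{eq:X}
t\,\partial_\alpha\big[f(k\,a(y,t))\big]=(X_\alpha f)(k\,a(y,t))\qquad\text{for }f\in C^\infty(G),\ k\in G.
\end{equation}

Let $\Gamma\subseteq PSL_2(\R)\subseteq PGL_2(\CC)\subseteq G$ uniformize a hyperbolic pair of pants with three funnels. It is a Schottky group of rank two. Let $\Lambda$ be its limit set and let $\cO:=\Sp^m\setminus\Lambda$. We use the following classical facts, see \cite{Mas88,McM98,Sul79}.
\begin{itemize}
\item The Hausdorff and box dimensions of $\Lambda$ agree, and they take every value in $(0,1)$ as the pair of pants varies. We choose $\Gamma$ so that they equal $\delta$.
\item The quotient $\Gamma\backslash\cO$ is the boundary of an orientable $(m+1)$-dimensional handlebody of genus two. Since $m\geq3$, its universal cover is $\cO$.
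\item As $\gamma\to\infty$ in $\Gamma$, its spherical derivative tends to zero locally uniformly in $\cO$. Equivalently, $|\gamma\hat\eta|\to\infty$ locally uniformly for $\eta\in\cO$.
\item The set $\{\Gamma k\colon k(0),k(\infty)\in\Lambda\}$ is compact in $\Gamma\backslash G$.
\end{itemize}
We set
\[
\cX:=\Gamma\backslash G,\qquad\cX_0:=\{\Gamma k\colon k(0)\in\cO\},\qquad\cK:=\{\Gamma k\colon k(\infty)\in\Lambda\},
\]
and we identify functions on $\cX$ with $\Gamma$-invariant functions on $G$. The set $\cX_0$ is open. The set $\cK$ is closed and invariant under right multiplication by $a(y,t)$. The continuous function $\varrho(k):=\dist(0,k^{-1}\Lambda\cap\R^m)$ satisfies
\begin{equation}\label{eq:rho}
\varrho(k\,a(y,t))=t^{-1}\dist(y,k^{-1}\Lambda\cap\R^m).
\end{equation}
By the last fact in the list, $\cK\cap\{\varrho\leq R\}$ is compact for every $R$.

\subsection{A quadratic system}

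\begin{lemma}[Algebraic model]\label{lemma:model}
There exist a smooth compact algebraic hypersurface $M\subseteq\R^{m+1}$, a covering $p\colon\cO\to M$ with deck group $\Gamma$, and smooth maps $Y\colon\cO\to G$ and $\sigma\colon M\to\Sp^m$ such that
\[
Y(\gamma\eta)=\gamma Y(\eta),\qquad Y^{-1}\mathrm dY=p^*\omega,\qquad\eta=Y(\eta)\,\sigma(p(\eta))
\]
for all $\gamma\in\Gamma$ and $\eta\in\cO$. Here $\omega$ is a matrix-valued $1$-form whose coefficients are rational functions without poles on $M$, and $\sigma=Q/|Q|$ for a polynomial map $Q$ without zeros on $M$.
\end{lemma}

\begin{proof}
Let
\[
M:=\Big\{(\lambda,v)\in\CC\times\R^{m-1}\colon|v|^2=(9-|\lambda|^2)\big(|\lambda|^2-\tfrac19\big)\big(|\lambda-1|^2-\tfrac19\big)\Big\}.
\]
This hypersurface bounds a thickening of a disk with two holes, which is an orientable handlebody of genus two. So $M$ is diffeomorphic to $\Gamma\backslash\cO$, and we obtain a covering $p$. The coordinate $\lambda$ induces an isomorphism from $\pi_1(M)\cong\Gamma$ onto $\pi_1(\CC\setminus\{0,1\})$.

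Since $\Gamma$ is free, it lifts to $SL_2(\CC)$. By Plemelj's theorem \cite{AB94}, every representation of $\pi_1(\CC\setminus\{0,1\})$ in $GL_2(\CC)$ is the monodromy of a linear differential system with rational coefficients which are holomorphic in $\CC\setminus\{0,1\}$. Thus there is a multivalued holomorphic invertible matrix $Y_0$ which is multiplied on the left by the elements of $\Gamma$ under continuation, and for which $Y_0^{-1}\mathrm dY_0$ is rational. Composing $Y_0$ with $\lambda\circ p$ and with the homomorphism $GL_2(\CC)\to PGL_2(\CC)\subseteq G$, we obtain $Y$ and $\omega$.

The map $\eta\mapsto Y(\eta)^{-1}\eta$ is $\Gamma$-invariant, so it defines a smooth map $M\to\Sp^m$. Approximate the latter in $C^1$ by $\sigma=Q/|Q|$, with $Q$ polynomial. The map $F(\eta):=Y(\eta)\,\sigma(p(\eta))$ commutes with $\Gamma$ and is $C^1$-close to the identity near a compact fundamental set. Hence it maps $\cO$ into $\cO$ and descends to a diffeomorphism of $\Gamma\backslash\cO$. It follows that $F$ is a diffeomorphism of $\cO$. We conclude by replacing $p$ and $Y$ with $p\circ F^{-1}$ and $Y\circ F^{-1}$.
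\end{proof}

For $\Gamma k\in\cX_0$, write $p=p(k(0))$ and $H:=Y(k(0))^{-1}k$. Both are $\Gamma$-invariant, and $H(0)=\sigma(p)$. We can therefore define a function $s>0$ and vector-valued functions $f_1,\dots,f_m,b$ on $\cX_0$ by
\begin{equation}\label{eq:frame}
Hn_0=s^{-1}\hat\sigma(p),\qquad He_j=f_j,\qquad Hn_\infty=s\,b.
\end{equation}
By \eqref{eq:a}, right multiplication by $a(0,t)$ multiplies $s$ by $t$ and leaves $p$, $f_j$ and $b$ unchanged.

\begin{lemma}[Quadratic system]\label{lemma:quadratic}
There is a finite list $q$ of functions on $\cX_0$, made of smooth functions of $p$ (among them $\hat\sigma(p)$) and of the components of $f_1,\dots,f_m,b$, and there is an integer $\ell\geq1$, with the following property. The map
\[
U:=s\,(q^I)_{|I|\leq\ell},
\]
whose components are $s$ times the monomials of degree at most $\ell$ in $q$, is an injective immersion of $\cX_0$. Moreover, for some bilinear maps $B_j$,
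\begin{equation}\label{eq:quadratic}
X_jU=B_j(U,U)\quad\text{for }j=1,\dots,m,\qquad X_dU=U.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cR$ be the smallest algebra of functions on $M$ which contains the polynomials and contains $h^{-1/2}$ whenever it contains a positive function $h$. It contains $\sigma$, the unit normal $\nu$ of $M$, the coefficients of $\omega$, and the inverse of each of its nowhere vanishing elements.

Every finite subset of $\cR$ lies in a finitely generated subalgebra which is closed under the components of the tangential gradient $\nabla^M$. Indeed, start from the coordinates and the inverse norm of the gradient of the defining polynomial. They generate an algebra with this property. The property persists when we adjoin $h^{-1/2}$, because $\nabla^Mh^{-1/2}=-\frac12(h^{-1/2})^3\,\nabla^Mh$.

Fix $j\leq m$. Differentiating \eqref{eq:frame} and using \eqref{eq:a}, we obtain
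\begin{align}
X_j(s^{-1})\,\hat\sigma+(\mathrm d\hat\sigma+\omega\hat\sigma)(s^{-1}X_jp)&=f_j,\label{eq:d1}\\
X_jf_i+\omega(X_jp)f_i&=\delta_{ij}\,s\,b,\label{eq:d2}\\
X_jb+s^{-1}(X_js)\,b+\omega(X_jp)\,b&=0.\label{eq:d3}
\end{align}
Consider the linear map
\[
A_p\colon\R\times T_pM\to\R^{m+1,1},\qquad A_p(c,w):=c\,\hat\sigma+(\mathrm d\hat\sigma+\omega\hat\sigma)(w).
\]
It is injective, because $\mathrm d(Y\hat\sigma)=Y(\mathrm d\hat\sigma+\omega\hat\sigma)$ and $\eta\mapsto Y(\eta)\sigma(p(\eta))$ is the identity. Extend $A_p$ by zero in the normal direction. By Cramer's rule, its left inverse $(A_p^TA_p+\nu\otimes\nu)^{-1}A_p^T$ has entries in $\cR$.

Choose a finitely generated subalgebra of $\cR$, closed under $\nabla^M$, whose generators include these entries, the coordinates, the components of $\hat\sigma$ and the coefficients of $\omega$. Let $q$ consist of the generators, evaluated at $p$, and of the components of $f_1,\dots,f_m,b$. By \eqref{eq:d1}, both $X_j(s^{-1})$ and $s^{-1}X_jp$ are polynomials in $q$. The chain rule, \eqref{eq:d2} and \eqref{eq:d3} then give
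\[
X_js=s^2r_j(q),\qquad X_jq=s\,R_j(q),
\]
for some polynomials $r_j$ and $R_j$. Let $\ell\geq1$ bound their degrees. For $|I|\leq\ell$, the function $X_j(s\,q^I)$ is $s^2$ times a polynomial of degree at most $2\ell$ in $q$, so it is a quadratic form in $U$. The equation $X_dU=U$ follows from the scaling of $s$ and $q$.

Finally, $U$ determines $(s,q)$, and hence $(p,H)$, in a smooth way. The pair $(p,H)$ determines $\Gamma k$ smoothly, since $\Gamma k=\Gamma\,Y(\eta)H$ for any $\eta\in\cO$ above $p$. So $U$ is an injective immersion.
\end{proof}

\begin{lemma}\label{lemma:size}
The function $s$, extended by $+\infty$ outside $\cX_0$, is continuous from $\cX$ to $(0,+\infty]$. On $\cK\cap\cX_0$, the functions $q$ are bounded and $C^{-1}\leq s\varrho\leq C$.
\end{lemma}

\begin{proof}
By \eqref{eq:frame}, $s=|Y(\eta)\hat\sigma(p)|/|kn_0|$ with $\eta=k(0)$. Write $\eta=\gamma\eta_0$, with $\eta_0$ in a compact fundamental set. Then $|Y(\eta)\hat\sigma(p)|$ is comparable to $|\gamma\hat\eta_0|$, which diverges as $\eta$ approaches $\Lambda$. This proves the first statement.

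Every point of $\cK\cap\{s=1\}$ has a representative $k$ with $k(0)$ in the fundamental set, $k(\infty)\in\Lambda$, and $|kn_0|$ comparable to $1$. Since these two sets are compact and disjoint, $\cK\cap\{s=1\}$ is compact. The functions $q$ and $s\varrho>0$ are continuous on $\cX_0$ and invariant under $a(0,t)$, so the second statement follows.
\end{proof}

Fix smooth functions $\chi,\vartheta\colon(0,+\infty]\to[0,1]$ as follows. We require $\chi=1$ on $(0,2]$ and $\chi=0$ on $[3,+\infty]$. We require $\vartheta=0$ on $(0,1]$, $\vartheta>0$ on $(1,+\infty]$ and $\vartheta=1$ on $[2,+\infty]$. Let $\iota$ be a smooth embedding of $\cX$ in a Euclidean space, and define
\[
E:=\big(\chi(s)U,\ \vartheta(s),\ \vartheta(s)\,\iota\big)\colon\cX\to\R^L.
\]
By Lemma~\ref{lemma:size}, $E$ is smooth. It is an injective immersion which omits the origin, as one sees from $\iota$ on $\{s>1\}$ and from $U$ on $\{s<2\}$. The sets $\cK\cap\{s\geq c\}$ are compact, and
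\begin{equation}\label{eq:E}
C^{-1}\min\{1,s\}\leq|E|\leq C\min\{1,s\}\qquad\text{on }\cK.
\end{equation}
Hence $E$ is a homeomorphism from $\cK$ onto a bounded, relatively closed subset of $\R^L\setminus\{0\}$.

\subsection{The calibrating field}
Along a solution of \eqref{eq:system}, the second identity in \eqref{eq:calib} says that $\Phi(u)/t^2$ is divergence-free. We build such a field by carrying the Rellich measure upward and smoothing it at scale $t$. This requires the measure to be locally finite, which is where the bound $\delta<m-2=d-3$ enters.

\begin{lemma}\label{lemma:field}
There is a smooth $\R^d$-valued map $\Psi$, defined in a neighborhood of $\cK$ in $\cX$, such that on $\cK$
\[
\sum_{\alpha=1}^dX_\alpha\Psi^\alpha=2\Psi^d>0,\qquad\text{and}\qquad\Psi=|U|^2e\quad\text{where $s$ is small}.
\]
\end{lemma}

\begin{proof}
For $k\in G$, let $s_k(y)$, $q_k(y)$ and $\mu_k(y)$ be the values of $s$, $q$ and $|U|^2$ at $k\,a(y,1)$. They are defined for $y\notin k^{-1}\Lambda$. If $\Gamma k\in\cK$, then Lemma~\ref{lemma:size} and \eqref{eq:rho} give
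\begin{equation}\label{eq:L1}
s_k(y)^2\leq C\dist(y,k^{-1}\Lambda\cap\R^m)^{-2}\in L^1_{\rm loc}(\R^m),
\end{equation}
because $\Lambda$ has box dimension $\delta<m-2$.

\emph{Step 1.} We show that, for $\varphi\in C_c^\infty(\R^m)$, the function $I(k):=\int\varphi\,\mu_k\dd y$ is finite and smooth near every $k_0$ with $\Gamma k_0\in\cK$. For $k$ near $k_0$ and $y$ near the support of $\varphi$, write
\[
k\,a(y,1)=k_0\,a(y',1)\,c,\qquad y':=k_0^{-1}k(y),
\]
where $c=c(k,y')\in G$ fixes $0$ and depends smoothly on $(k,y')$. Right multiplication by $c$ leaves $p$ unchanged and replaces $H$ by $Hc$. Moreover $cn_0$ is a multiple of $n_0$, and $ce_j$ lies in the span of $n_0,e_1,\dots,e_m$. By \eqref{eq:frame}, it follows that $\mu_k(y)$ equals $s_{k_0}(y')^2$ times a polynomial in $q_{k_0}(y')$ and $1/s_{k_0}(y')$, whose coefficients are smooth in $c$. These arguments are locally bounded in $y'$, by Lemma~\ref{lemma:size}.

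After the change of variables $y\mapsto y'$, the function $I(k)$ is therefore a finite sum of integrals $\int\varphi_i(k,y')h_i(y')\dd y'$. Here $\varphi_i$ is smooth and compactly supported in $y'$, and $h_i\in L^1_{\rm loc}$ by \eqref{eq:L1}. This proves the claim.

\emph{Step 2.} Let $\psi\in C_c^\infty(\R^m)$ be nonnegative and supported in the unit ball, with $\psi(0)>0$ and $\int\psi=1$. Set $\psi_t(w):=t^{-m}\psi(w/t)$ and $h_k(y,t):=\chi(ts_k(y))\,\mu_k(y)$. The function $h_k$ is smooth in $(k,y,t)$. Define $V_k=(V_k',V_k^d)$ on $\R^d_+$ by
\begin{align*}
V_k^d&:=h_k+\psi_t*(\mu_k-h_k),\\
V_k'&:=\Big(\frac wt\,\psi_t\Big)*(\mu_k-h_k)-\int_{\R^m}\int_0^1w\,\psi_t(w)\,\partial_th_k(y-\tau w,t)\dd\tau\dd w,
\end{align*}
where the convolutions are in $y$. We have
\[
\partial_tV_k^d=(\partial_t\psi_t)*(\mu_k-h_k)+\big(\partial_th_k-\psi_t*\partial_th_k\big).
\]
Since $\partial_t\psi_t=-\dive(w\psi_t/t)$ and $f(y)-f(y-w)=\int_0^1w\cdot\nabla f(y-\tau w)\dd\tau$, the right-hand side equals $-\dive_yV_k'$. Thus $\dive V_k=0$ whenever $\Gamma k\in\cK$.

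Set $\Psi(k):=V_k(0,1)$. By Step 1, $\Psi$ is smooth near $\cK$. For $k'=k\,a(y,t)$ we have $s_{k'}(w)=t\,s_k(y+tw)$ and $\mu_{k'}(w)=t^2\mu_k(y+tw)$, whence
\[
\Psi(k\,a(y,t))=t^2\,V_k(y,t).
\]
By \eqref{eq:X}, the equation $\dive V_k=0$ becomes $\sum_\alpha X_\alpha\Psi^\alpha=2\Psi^d$.

Both terms of $V_k^d(0,1)$ are nonnegative. If the first one vanishes, then $\mu_k-h_k>0$ almost everywhere near $y=0$, so the second one is positive. Finally, if $\Gamma k\in\cK$ and $s(k)$ is small, then $\varrho(k)$ is large, and so $s_k\leq1$ in the unit ball. In that case $\Psi(k)=\mu_k(0)\,e=|U(k)|^2e$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[\bf Proof of Theorem~\ref{thm:sharp}]
Let $\cN:=\Sp^L=\R^L\cup\{\infty\}$ and $z_0:=0$. Near the origin we use the Euclidean coordinates $z$. We extend the $B_j$ to bilinear maps on $\R^L$ which involve only the first block of coordinates.

\emph{The fields.} We first choose smooth vector fields $\tilde\xi_\alpha$ on $\cN$ and a smooth map $\Phi\colon\cN\to\R^d$, with $\Phi^d>0$ on $\cN\setminus\{0\}$, such that
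\begin{gather}
\tilde\xi_\alpha\circ E=X_\alpha E\quad\text{and}\quad\Phi\circ E=\Psi\qquad\text{on }\cK,\label{eq:onK}\\
\tilde\xi_j(z)=B_j(z,z),\quad\tilde\xi_d(z)=z\quad\text{and}\quad\Phi(z)=|z|^2e\qquad\text{near }z=0.\label{eq:near0}
\end{gather}
By \eqref{eq:quadratic}, \eqref{eq:E} and Lemma~\ref{lemma:field}, these two requirements are compatible near the origin. Near a point of $E(\cK)$, local extensions exist because $E$ is an immersion and $E|_{\cK}$ is a homeomorphism onto its image. Near any other point there is no constraint. A partition of unity glues the local choices.

The flows of the $X_\alpha$ preserve $\cK$, so we may differentiate \eqref{eq:onK} along them. By Lemma~\ref{lemma:field}, this gives $\mathrm d\Phi[\tilde\xi]=2\Phi^d$ on $E(\cK)$. The same identity holds near $0$ by \eqref{eq:near0}. In particular, the zeros of $\mathrm d\Phi$ other than the origin form a compact set disjoint from $E(\cK)\cup\{0\}$. Now $\mathrm d\Phi$ is a section of a bundle of rank $dL>L$. By Sard's theorem, a small perturbation of $\Phi$ near this compact set removes these zeros and keeps all the properties above. We can then define
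\[
\xi:=\tilde\xi+\frac{2\Phi^d-\mathrm d\Phi[\tilde\xi]}{|\nabla\Phi|^2}\,\nabla\Phi,\qquad\text{where }\nabla\Phi=(\nabla\Phi^1,\dots,\nabla\Phi^d).
\]
This field agrees with $\tilde\xi$ on $E(\cK)$ and near $0$, and it satisfies $\mathrm d\Phi[\xi]=2\Phi^d$ everywhere.

\emph{The integrand.} Near the origin and on $\cN\setminus\{0\}$, respectively, set
\[
W^{(0)}(z,\zeta):=|\zeta_d|^2+\sum_{j=1}^m|\zeta_j-B_j(z,\zeta_d)|^2,\qquad
W^{(1)}(z,\zeta):=\frac{\mathrm d\Phi[\zeta]^2}{4\Phi^d}+\Big|\zeta-\frac{\mathrm d\Phi[\zeta]}{2\Phi^d}\,\xi\Big|^2.
\]
Both forms are smooth and positive definite, and both satisfy $2W^{(i)}(z;\xi,\zeta)=\mathrm d\Phi[\zeta]$. These properties are stable under convex combinations. Gluing the two forms with a cutoff, we obtain an elliptic integrand $W$ on $\cN$ which satisfies \eqref{eq:calib} and $W(0,\zeta)=|\zeta|^2$. In particular, (II) holds.

\emph{The map.} Fix $k_0$ with $k_0(\infty)\in\Lambda$, and let $S:=k_0^{-1}\Lambda\cap\R^m$, a closed set of dimension $\delta$. Define
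\[
u(y,t):=E(k_0\,a(y,t)).
\]
This map is smooth in $\R^d_+$, and it solves \eqref{eq:system} by \eqref{eq:X} and \eqref{eq:onK}. By \eqref{eq:rho}, \eqref{eq:E} and Lemma~\ref{lemma:size},
\begin{equation}\label{eq:size}
C^{-1}\min\Big\{1,\frac t{\dist(y,S)}\Big\}\leq|u(y,t)|\leq C\min\Big\{1,\frac t{\dist(y,S)}\Big\}.
\end{equation}
Hence $|\nabla u|\leq C|u|/t\leq C/\dist(y,S)$. By \eqref{eq:L1}, $u$ has finite energy in every half-ball, and its trace is $0$. By Proposition~\ref{prop:calib}, $u$ is a half-space minimizer. Finally, \eqref{eq:size} shows that $u$ is continuous near $(y,0)$ if $y\notin S$, and discontinuous at $(y,0)$ if $y\in S$. Thus $\Sing(u)=S\times\{0\}$.
\end{proof}

\begin{remark}\label{rmk:euclid}
One can keep $\R^L$ as the target. It suffices to take $\xi=(0,\dots,0,z)$, $\Phi=|z|^2e$ and $W=|\zeta|^2$ for large $|z|$. The proof of Proposition~\ref{prop:calib} still applies, since $|\Phi|\leq C|z|^2$ and $|\mathrm d\Phi|\leq C|z|$. We obtain a functional $\int A(u)\nabla u\cdot\nabla u$, with $A$ smooth, uniformly positive definite and equal to the identity outside a compact set. It has a bounded minimizer which vanishes on $\partial\R^d_+$ and is discontinuous on $S\times\{0\}$.
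\end{remark}

\end{document}
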